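\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\flow}{f_{\rm low}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\med}{median}

\title{An Optimal Method and Matching Lower Bounds for\\ Nonsmooth Equality Constrained Stochastic Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case complexity of minimizing a stochastic objective subject to deterministic equality constraints when all functions are only Lipschitz continuous. Our method alternates between steps on a merit function whose penalty vanishes in a band around the feasible set and randomized feasibility steps. Under a nonsmooth version of LICQ, it finds a point with constraint violation at most $\epsilon_c$ that satisfies Clarke's multiplier rule with Goldstein radius $\delta$ and expected residual $\epsilon$. It needs $\cO(\delta^{-1}\epsilon^{-3})$ stochastic gradients and $\cO(\delta^{-1}\epsilon^{-3}+\log(1/\epsilon_c))$ constraint evaluations, in any dimension. We then prove that every randomized algorithm needs $\Omega(\delta^{-1}\epsilon^{-3})$ evaluations of the objective, and as many evaluations of the constraints, even when all values and subgradients are exact. The lower bound holds whenever $\log(1/\delta)$ is at most a small multiple of $\epsilon^{-1/3}$. It also applies without constraints, where it shows that the known rate for finding Goldstein stationary points is optimal in the absence of noise.
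\end{abstract}

\section{Introduction}\label{sec:intro}

We study the problem
\begin{equation}\label{eq:problem}
\min_{x\in\R^n}\ f(x)=\E[F(x,\omega)]\quad\text{s.t.}\quad c(x)=0,
\end{equation}
where $f:\R^n\to\R$ and $c:\R^n\to\R^m$ are Lipschitz continuous, but need not be differentiable or convex. The constraints can be evaluated exactly, while the objective is available through stochastic gradients. Constrained training of neural networks is a leading source of such problems. A single ReLU activation in the constraints is enough to make them nonsmooth.

For smooth problems, stochastic Sequential Quadratic Optimization (SQP) methods were introduced in \cite{BCRZ}. A worst-case complexity of $\tilde\cO(\epsilon^{-4})$ for stationarity and $\tilde\cO(\epsilon_c^{-2})$ for feasibility was proved in \cite{COR}. O'Neill \cite{ONeill} observed that the step toward feasibility is free of gradient noise, gave it a separate stepsize, and obtained $\cO(\epsilon^{-4})$ and $\cO(\epsilon_c^{-1})$. Later work treats inexact subproblem solutions \cite{OT}, inequality constraints \cite{GT} and stochastic constraints \cite{CSWX}. The analysis of SQP steps rests on the accuracy of the linearized constraints, and its bounds become infinite when the Jacobian is not Lipschitz continuous. We ask whether the message of \cite{ONeill} survives without smoothness. Can \eqref{eq:problem} still be solved at the unconstrained rate? Is feasibility still cheap? Are exact constraints still cheaper than a noisy objective?

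For Lipschitz functions, the standard target uses the Goldstein subdifferential $\partial_\delta$ \cite{Goldstein,ZLJSJ}, which is the convex hull of the subgradients in a ball of radius $\delta$. We seek a pair $(x,y)$ with
\begin{equation}\label{eq:goal}
\E[\chi_\delta(x,y)]\le\epsilon,\quad \|c(x)\|_\infty\le\epsilon_c,\quad\text{where}\quad
\chi_\delta(x,y):=\dist\Big(0,\ \partial_\delta f(x)+\sum_{i=1}^m y_i\,\partial_\delta c_i(x)\Big).
\end{equation}
When all three tolerances are zero, this is the multiplier rule of Clarke \cite{Clarke76} in its normal form.

Without constraints, $\tilde\cO(\delta^{-1}\epsilon^{-3})$ exact subgradients suffice \cite{ZLJSJ,DDLPY,TZS}, and so do $\cO(\delta^{-1}\epsilon^{-3})$ stochastic ones \cite{CMO}. Randomization is necessary \cite{JKLSZ}. Extensions are known for Lipschitz inequality constraints \cite{GJ}, convex feasible sets \cite{BK} and smooth manifolds \cite{SSS}; see \cite{DY} for deterministic algorithms with an inequality constraint. For nonsmooth equality constraints, we know only of asymptotic results, such as \cite{XDHT}. The usual reductions fail here. For example, let $f(u,v)=u$ and $c(u,v)=v-|u|$. At the origin $\chi_\delta\ge1/\sqrt2$ for every $y$ and $\delta$. Yet the origin is Clarke stationary for $f+\Lambda|c|$ for every $\Lambda\ge1$, and it is a KKT point for the pair of inequalities $\pm c\le0$. The reason is that $\partial c-\partial c\neq\{0\}$, so multipliers of opposite signs do not cancel.

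Lower bounds have also been incomplete. The bound $\Omega(\delta^{-1}\epsilon^{-3})$ of \cite{CMO} is derived from the smooth construction of \cite{ACDFSW}. It relies on gradient noise and, for unit Lipschitz constant and unit initial gap, requires $\delta\gtrsim\epsilon$. With exact subgradients, the lower bounds for randomized methods that we know of \cite{KS,CDHS} are polynomially smaller. The noiseless bounds of \cite{XY} concern oracles that return only function values.

We answer the three questions above with two theorems.
\begin{itemize}
\item Theorem~\ref{thm:upper} attains \eqref{eq:goal} with $\cO(\delta^{-1}\epsilon^{-3})$ stochastic gradients. The tolerance $\epsilon_c$ costs only $\cO(\log(1/\epsilon_c))$ further constraint evaluations. To our knowledge, this is the first complexity bound for general Lipschitz equality constraints.
\item Theorem~\ref{thm:lower} shows that $\Omega(\delta^{-1}\epsilon^{-3})$ queries are needed to find a Goldstein stationary point with an \emph{exact} oracle. Hence our method is optimal in $\delta$ and $\epsilon$, both for the objective and for the constraints (Corollary~\ref{cor:lower}). In particular, an exact nonsmooth constraint is as expensive as a noisy objective, even when the objective is linear and known.
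\end{itemize}
Table~\ref{tab:complexity} compares these results with earlier ones.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
{\bf Result}&{\bf Functions}&{\bf Constraints, oracle}&{\bf Stationarity}&{\bf Feasibility}\\\hline
\cite{COR}&smooth&equality, noisy&$\tilde\cO(\epsilon^{-4})$&$\tilde\cO(\epsilon_c^{-2})$\\
\cite{ONeill}&smooth&equality, noisy&$\cO(\epsilon^{-4})$&$\cO(\epsilon_c^{-1})$\\
\cite{CMO}&Lipschitz&none, noisy&$\cO(\delta^{-1}\epsilon^{-3})$&--\\
\cite{GJ}&Lipschitz&inequality, exact&$\tilde\cO(\delta^{-1}\epsilon^{-3})$&feasible start\\
Theorem~\ref{thm:upper}&Lipschitz&equality, noisy&$\cO(\delta^{-1}\epsilon^{-3})$&$\cO(\log(1/\epsilon_c))$\\\hline
\cite{CMO}, $\delta\gtrsim\epsilon$&Lipschitz&none, noisy&$\Omega(\delta^{-1}\epsilon^{-3})$&--\\
Theorem~\ref{thm:lower}, Corollary~\ref{cor:lower}&Lipschitz&none or equality, exact&$\Omega(\delta^{-1}\epsilon^{-3})$&--\\\hline
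\end{tabular}
\caption{Upper and lower complexity bounds. Each constrained upper bound uses its own constraint qualification. The last row requires $\log(1/\delta)\lesssim\epsilon^{-1/3}$.}
\label{tab:complexity}
\end{table}

Our inner loop is the online-to-nonconvex conversion of \cite{CMO}. Exact penalties, relaxed equalities and restoration phases are classical; see, e.g., \cite{Martinez}. What makes them work together is a band so wide that no multiplier can change sign during one inner loop, and so narrow that feasibility can be restored within the Goldstein radius. The lower bound uses hidden random directions as in \cite{NY,WS,CDHS}. It has two further ingredients. A median replaces the maximum in Nemirovski's function, and a binary tree joins many copies of it with almost no growth in the Lipschitz constant.

Section~\ref{sec:alg} states the algorithm and its basic properties. Section~\ref{sec:analysis} proves the upper bound and Section~\ref{sec:lower} the lower bounds. Section~\ref{sec:conclusion} lists what remains open.

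\subsection{Notation}

The Euclidean norm is $\|\cdot\|$, and $\N=\{0,1,\dots\}$. We set $a_+=\max\{a,0\}$ and $a_-=\max\{-a,0\}$, componentwise for vectors, and $\log_+a=(\log a)_+$. The symbol $\tilde\cO$ hides logarithmic factors. For a Lipschitz function $h$, $\partial h$ is the Clarke subdifferential and
\[
\partial_\delta h(x):=\conv\textstyle\bigcup_{\|x'-x\|\le\delta}\partial h(x').
\]
We use two standard facts. First, $\partial h(x)$ contains $\nabla h(x)$ when this exists, and it is the convex hull of the limits of gradients at points tending to $x$ outside any given null set \cite[Section 2.5]{Clarke83}. Second, the gradient of a finite maximum or minimum of Lipschitz functions equals, almost everywhere, the gradient of each function that attains it.

\subsection{Assumptions and Background}

Fix a starting point $x_0$ and a radius $\delta>0$, and write $q(x):=\|c(x)\|_\infty$.

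\begin{assumption}\label{as:lip}
The function $f$ is $G$-Lipschitz, and $f\ge\flow$ on the feasible set. Each $c_i$ is $G_c$-Lipschitz. At a point $x$ where $f$ is differentiable, the oracle returns a vector $g$ with $\E[g]=\nabla f(x)$ and $\E[\|g\|^2]\le G^2$, conditionally on the past. A constraint evaluation returns $c(x)$ and the gradients of the $c_i$ that exist.
\end{assumption}

\begin{assumption}\label{as:licq}
There is $\mu>0$ such that, at every $x$ with $q(x)\le\bar q:=\max\{q(x_0),\mu\delta\}$,
\[
\Big\|\sum_{i=1}^m y_iv_i\Big\|\ge\mu\|y\|_1\quad\text{for all } y\in\R^m\text{ and } v_i\in\partial_\delta c_i(x).
\]
\end{assumption}

Assumption~\ref{as:licq} is the Goldstein form of the linear independence constraint qualification (LICQ). For smooth constraints and small $\delta$, it follows from the uniform rank condition used in \cite{BCRZ,ONeill}; see Corollary~\ref{cor:smooth}. It holds for every $\delta$, with $\mu=m^{-1/2}$, when $c(u,v)=v-\psi(u)$ for an arbitrary Lipschitz map $\psi$. We define the condition number and the initial gap by
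\[
\kappa:=G_c/\mu\ge1,\qquad \Delta\ge f(x_0)-\flow+4G\,q(x_0)/\mu .
\]
The merit function has a merit parameter $\tau\ge0$ and a band of half-width $\nu>0$:
\begin{equation}\label{eq:merit}
\phi(x):=\tau f(x)+(q(x)-\nu)_+ .
\end{equation}

\section{Algorithm and Basic Properties}\label{sec:alg}

The basic routine, Algorithm~\ref{alg:sweep}, takes $T$ short steps on $\phi$, of total length at most $\rho$. Each step uses one stochastic gradient and the gradient of at most one constraint. When $\tau=0$, no stochastic gradient is drawn. The random perturbation $\xi_t$ ensures that, almost surely, all functions are differentiable at the query points.

\begin{algorithm}[ht]
\caption{$\textsc{Sweep}(x,\tau,\nu,\rho,T)$}\label{alg:sweep}
\begin{algorithmic}[1]
\State Set $D\gets\rho/T$, $\eta\gets D/(2G_c\sqrt T)$, $x^0\gets x$ and $d_1\gets0$.
\For{$t=1,\dots,T$}
\State Draw $s_t$ uniformly from $[0,1]$ and $\xi_t$ uniformly from $\{\|\xi\|\le D\}$.
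\State Set $p_t\gets x^{t-1}+s_td_t+\xi_t$ and $x^t\gets x^{t-1}+d_t$.
\State If $q(p_t)>\nu$, set $y_t\gets\sign(c_i(p_t))e_i$ for the first $i$ with $|c_i(p_t)|=q(p_t)$. Otherwise set $y_t\gets0$.
\State Draw a stochastic gradient $g_t$ at $p_t$ and set $\gamma_t\gets\tau g_t+\sum_iy_{t,i}\nabla c_i(p_t)$.
\State Let $d_{t+1}$ be the projection of $d_t-\eta\gamma_t$ onto $\{\|d\|\le D\}$.
\EndFor
\State \Return $x^+:=x^T$ and $\bar y:=\frac1T\sum_ty_t$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:restore} plays the role of the normal step in SQP. It applies the same routine with $\tau=0$, and it uses the exact constraint values to reject unsuccessful trials.

\begin{algorithm}[ht]
\caption{$\textsc{Restore}(x,q_*)$}\label{alg:restore}
\begin{algorithmic}[1]
\While{$q(x)>q_*$}
\State Set $r\gets\min\{q(x)/(8G_c),\ \delta/2\}$.
\State Compute $x^+$ by $\textsc{Sweep}(x,\,0,\,q(x)/2,\,r,\,T_0)$ with $T_0:=\lceil(40\kappa)^2\rceil$.
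\State If $q(x^+)\le q(x)-\mu r/2$, accept the trial and set $x\gets x^+$.
\EndWhile
\State \Return $x$.
\end{algorithmic}
\end{algorithm}

The full method is Algorithm~\ref{alg:main}. Its parameters are
\begin{equation}\label{eq:params}
\tau=\frac{\mu}{4G},\quad \rho=\frac{\delta}{10\kappa},\quad \nu=2G_c\rho=\frac{\mu\delta}{5},\quad
T=\Big\lceil\Big(\frac{80\kappa G}{\epsilon}\Big)^2\Big\rceil,\quad
K=\Big\lceil\frac{2(\Delta+G\delta)}{\rho\epsilon}\Big\rceil .
\end{equation}

\begin{algorithm}[ht]
\caption{Banded Merit Function Method}\label{alg:main}
\begin{algorithmic}[1]
\State Set $x_1\gets\textsc{Restore}(x_0,2\nu)$.
\For{$k=1,\dots,K$}
\State Set $(x_k^+,\bar y_k)\gets\textsc{Sweep}(x_k,\tau,\nu,\rho,T)$.
\State Set $x_{k+1}\gets\textsc{Restore}(x_k^+,2\nu)$.
\EndFor
\State Draw $k^*$ uniformly from $\{1,\dots,K\}$.
\State \Return $\hat x:=\textsc{Restore}(x_{k^*},\epsilon_c)$ and $\hat y:=\bar y_{k^*}/\tau$.
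\end{algorithmic}
\end{algorithm}

\subsection{Properties of Algorithm \ref{alg:sweep}}

By construction,
\begin{equation}\label{eq:radius}
\|x^+-x\|\le\rho\qquad\text{and}\qquad\|p_t-x\|\le2\rho\ \text{ for all }t.
\end{equation}
Each $p_t$ has a density given the past. Thus, almost surely,
\[
\nabla\phi(p_t)=\tau\nabla f(p_t)+\textstyle\sum_iy_{t,i}\nabla c_i(p_t).
\]
We write $\bar\gamma:=\frac1T\sum_t\nabla\phi(p_t)$. The first lemma is a pathwise form of the argument in \cite{CMO}.

\begin{lemma}\label{lem:descent}
Let Assumption~\ref{as:lip} hold and let $\tau G\le G_c$. Then
\[
\phi(x^+)-\phi(x)\le-\rho\|\bar\gamma\|+\rho\,\mathcal E
\]
for a random variable $\mathcal E\ge0$ with $\E[\mathcal E]\le10G_c/\sqrt T$.
\end{lemma}

\begin{proof}
Let $B=2G_c$. Then $\phi$ is $B$-Lipschitz, and $\gamma_t$ has conditional second moment at most $B^2$. Let $\hat\phi(\cdot)=\E[\phi(\cdot+\xi)]$, with $\xi$ uniform in the ball of radius $D$. This function is continuously differentiable, and $|\hat\phi-\phi|\le BD$. Given the first $t-1$ iterations, the expectation of $\gamma_t^Td_t$ is
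\[
\int_0^1\nabla\hat\phi(x^{t-1}+sd_t)^Td_t\,ds=\hat\phi(x^t)-\hat\phi(x^{t-1}).
\]
Therefore
\[
\phi(x^+)-\phi(x)\le\textstyle\sum_t\gamma_t^Td_t+|M_1|+2BD,
\]
where $M_1$ is a sum of martingale differences with $\E[M_1^2]\le TB^2D^2$.

For $\|u\|\le D$, nonexpansiveness of the projection gives
\[
\|d_{t+1}-u\|^2\le\|d_t-u\|^2-2\eta\gamma_t^T(d_t-u)+\eta^2\|\gamma_t\|^2 .
\]
Summing over $t$ and minimizing over $u$,
\[
\sum_t\gamma_t^Td_t\le-D\Big\|\sum_t\gamma_t\Big\|+\frac{D^2}{2\eta}+\frac\eta2\sum_t\|\gamma_t\|^2 .
\]
The last two terms together have expectation at most $DB\sqrt T$. Finally, $\sum_t\gamma_t=T\bar\gamma+M_2$, where $M_2$ is a sum of martingale differences with $\E[\|M_2\|^2]\le TB^2$. Let $\rho\mathcal E$ be the sum of $|M_1|$, $2BD$, $D\|M_2\|$ and these two terms. Its expectation is at most $DB(3\sqrt T+2)\le5\rho B/\sqrt T$.
\end{proof}

The next lemma explains the band. It turns the $T$ different multipliers $y_t$ into a single one.

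\begin{lemma}\label{lem:band}
Let Assumption~\ref{as:lip} hold and let $\nu\ge2G_c\rho$. Then, almost surely,
\[
\bar\gamma\in\tau\,\partial_{2\rho}f(x)+\sum_{i=1}^m\bar y_i\,\partial_{2\rho}c_i(x),
\]
and $\|\bar y\|_1$ is the fraction of indices $t$ with $q(p_t)>\nu$.
\end{lemma}

\begin{proof}
Suppose that $y_{t,i}>0>y_{t',i}$. Then $c_i(p_t)-c_i(p_{t'})>2\nu\ge4G_c\rho$, which contradicts \eqref{eq:radius}. So, for each $i$, the nonzero numbers $y_{t,i}$ have a common sign. This gives the formula for $\|\bar y\|_1$. It also shows that $\frac1T\sum_ty_{t,i}\nabla c_i(p_t)$ is $\bar y_i$ times an average of gradients $\nabla c_i(p_t)$. By \eqref{eq:radius}, such an average lies in $\partial_{2\rho}c_i(x)$, and the average of the $\nabla f(p_t)$ lies in $\partial_{2\rho}f(x)$.
\end{proof}

\subsection{Properties of Algorithm \ref{alg:restore}}

\begin{lemma}\label{lem:restore}
Let Assumptions~\ref{as:lip} and~\ref{as:licq} hold, let $q(x)\le\bar q$, and let $q_*>0$.
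\begin{enumerate}
\item[(a)] Each trial of $\textsc{Restore}(x,q_*)$ is accepted with conditional probability at least $1/2$.
\item[(b)] The routine terminates almost surely, at a point within distance $2q(x)/\mu$ of $x$.
\item[(c)] If $q(x)\le\mu\delta$, at most $1+16\kappa\log_+(q(x)/q_*)$ trials are accepted.
\item[(d)] There is a feasible point within distance $2q(x)/\mu$ of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Accepted trials decrease $q$, so every trial starts at a point with $q\le\bar q$. Consider one such trial, and call its starting point $x$. Within distance $2r$ of $x$ we have $q\ge\frac34q(x)$, so there the merit function of the trial is $q-q(x)/2$. Since $q(x)/2\ge2G_cr$, Lemma~\ref{lem:band} applies, with $\|\bar y\|_1=1$. Since $2r\le\delta$, Assumption~\ref{as:licq} gives $\|\bar\gamma\|\ge\mu$. By Lemma~\ref{lem:descent},
\[
q(x^+)\le q(x)-\mu r+r\mathcal E,\qquad \E[\mathcal E]\le10G_c/\sqrt{T_0}\le\mu/4 .
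\]
Markov's inequality proves (a).

An accepted trial moves by at most $r$ and decreases $q$ by at least $\mu r/2$. This bounds the total distance traveled by $2q(x)/\mu$. It also bounds the number of accepted trials, since $r$ is bounded away from zero while $q>q_*$. This proves (b). If $q\le\mu\delta$, then $r=q/(8G_c)$, and each accepted trial multiplies $q$ by at most $1-1/(16\kappa)$. This proves (c).

By (a), an acceptable step exists at every point with $0<q\le\bar q$. Repeating such steps gives a sequence of total length at most $2q(x)/\mu$ along which $q$ tends to zero. Its last point, or its limit, proves (d).
\end{proof}

\section{Convergence Analysis}\label{sec:analysis}

We can now prove the first main result.

\begin{theorem}\label{thm:upper}
Let Assumptions~\ref{as:lip} and~\ref{as:licq} hold, let $\epsilon\in(0,G]$ and $\epsilon_c>0$, and choose the parameters as in \eqref{eq:params}. Then, almost surely, Algorithm~\ref{alg:main} terminates with $\|c(\hat x)\|_\infty\le\epsilon_c$ and $\|\hat y\|_1\le4G/\mu$. Moreover,
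\[
\E[\chi_\delta(\hat x,\hat y)]\le\epsilon .
\]
The algorithm uses
\[
KT=\cO\Big(\frac{\kappa^3G^2(\Delta+G\delta)}{\delta\epsilon^3}\Big)
\]
stochastic gradients and, in expectation, $\cO\big(KT+\kappa^3\log_+(\mu\delta/\epsilon_c)\big)$ constraint evaluations. The hidden constants are absolute.
\end{theorem}

\begin{proof}
Every $x_k$ with $k\ge1$ satisfies $q(x_k)\le2\nu=\frac25\mu\delta$. Hence $q(x_k^+)\le2\nu+G_c\rho=\mu\delta/2$, and Lemma~\ref{lem:restore} applies to every call of \textsc{Restore}. This gives termination and feasibility. The bound on $\hat y$ follows from $\|\bar y_k\|_1\le1$. In the rest of the proof, $\phi$ is the merit function \eqref{eq:merit} with the values of $\tau$ and $\nu$ in \eqref{eq:params}.

We first show that restoration decreases $\phi$. Consider an accepted trial in line 1 or line 4 of Algorithm~\ref{alg:main}. It starts at a point with $q>2\nu$, so its radius satisfies $r\ge\nu/(4G_c)=\rho/2$. It ends at a point where the violation is at least $\frac78q>\nu$. The penalty in $\phi$ therefore decreases by at least $\mu r/2$, while $\tau f$ increases by at most $\tau Gr=\mu r/4$. Thus $\phi$ decreases by at least $\mu\rho/8$.

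Let $A$ be the number of these accepted trials. Let $\bar\gamma_k$ and $\mathcal E_k$ be the quantities of Lemma~\ref{lem:descent} for the sweep from $x_k$. Adding all changes in $\phi$,
\[
\rho\sum_{k=1}^K\|\bar\gamma_k\|+\frac{\mu\rho}8A\le\phi(x_0)-\phi(x_{K+1})+\rho\sum_{k=1}^K\mathcal E_k .
\]
By Lemma~\ref{lem:restore}(d), $x_{K+1}$ is within distance $\delta$ of a feasible point, so $\phi(x_{K+1})\ge\tau(\flow-G\delta)$. Also, $\phi(x_0)\le\tau(\flow+\Delta)$ and $\E[\mathcal E_k]\le10G_c/\sqrt T\le\tau\epsilon/2$. By the choice of $K$,
\begin{equation}\label{eq:sum}
\rho\sum_{k=1}^K\E[\|\bar\gamma_k\|]+\frac{\mu\rho}8\E[A]\le\tau(\Delta+G\delta)+\frac{K\rho\tau\epsilon}2\le K\rho\tau\epsilon .
\end{equation}

By Lemma~\ref{lem:restore}(b), $\|\hat x-x_{k^*}\|\le\frac45\delta$. Since $2\rho\le\delta/5$, the ball of radius $2\rho$ around $x_{k^*}$ lies in the ball of radius $\delta$ around $\hat x$. Lemma~\ref{lem:band} now gives $\chi_\delta(\hat x,\hat y)\le\|\bar\gamma_{k^*}\|/\tau$. By \eqref{eq:sum}, the expectation of this quantity is at most $\epsilon$.

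It remains to count constraint evaluations. The sweeps in line 3 use $KT$ of them. By \eqref{eq:sum}, $\E[A]\le2K\epsilon/G\le2K$. By Lemma~\ref{lem:restore}(a), the expected number of trials is at most twice the expected number of accepted trials. Each trial costs $\cO(T_0)$ evaluations, and $T_0\le T$. Thus lines 1 and 4 cost $\cO(KT)$ in expectation. By Lemma~\ref{lem:restore}(c), the last call costs $\cO(T_0(1+\kappa\log_+(\mu\delta/\epsilon_c)))$ in expectation.
\end{proof}

The theorem contains the smooth rate of \cite{ONeill} as a special case.

\begin{corollary}\label{cor:smooth}
Let Assumption~\ref{as:lip} hold. Suppose that $\nabla f$ and each $\nabla c_i$ are $L$-Lipschitz, and that the constraint Jacobian has full row rank with singular values at least $\sigma>0$ everywhere. Then, for all sufficiently small $\epsilon$, Algorithm~\ref{alg:main} with $\delta=\Theta(\epsilon)$ attains
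\[
\E[\|\nabla f(\hat x)+\nabla c(\hat x)\hat y\|]\le2\epsilon\quad\text{and}\quad\|c(\hat x)\|_\infty\le\epsilon_c
\]
with $\cO(\epsilon^{-4})$ stochastic gradients and $\cO(\epsilon^{-4}+\log_+(1/\epsilon_c))$ expected constraint evaluations.
\end{corollary}

\begin{proof}
Every element of $\partial_\delta c_i(x)$ is within $L\delta$ of $\nabla c_i(x)$, and likewise for $f$. Hence Assumption~\ref{as:licq} holds with $\mu=\sigma/(2\sqrt m)$ whenever $L\delta\le\mu$. For the same reason,
\[
\|\nabla f(x)+\nabla c(x)y\|\le\chi_\delta(x,y)+L\delta(1+\|y\|_1).
\]
Take $\delta=\epsilon/(L(1+4G/\mu))$ in Theorem~\ref{thm:upper}.
\end{proof}

\begin{remark}
The proofs use exact constraint \emph{values}, but not exact constraint gradients. They remain valid if $\nabla c_i(p_t)$ is replaced in $\gamma_t$ by an unbiased estimate with second moment at most $G_c^2$.
\end{remark}

\section{Lower Bounds}\label{sec:lower}

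In this section, an \emph{exact local oracle} for $h$ may return any information that is determined by the restriction of $h$ to every neighborhood of the query point. This includes $h(x)$ and the whole set $\partial h(x)$. Algorithms may be randomized, and they may query and output arbitrary points.

The hard function forces an algorithm to solve $2^J$ subproblems in order. In each of them, it must raise the median of $N$ hidden coordinates, and one query reveals only one of these. We use the median because a minimum of $N$ coordinates, scaled in the same way, varies by order $\sqrt N$ on a ball of constant radius, whereas the median cannot fall by more than a constant. The subproblems are the leaves of a binary tree. Each node has a further hidden coordinate, its \emph{key}, which opens the next part of the tree. The higher the node, the farther its key must be moved. This keeps the Lipschitz constant small.

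\subsection{The Hard Function}

Fix $J\in\N$ and an odd integer $N\ge J^6$. Let $r:=10^{-3}$ and $\theta:=N^{-3/2}/100$. Let $H_0:=1$ and, for $j\in\N$,
\[
\ell_j:=\frac{2^j}{(j+1)^2},\quad\lambda_j:=120(j+1)^2,\quad\sigma_j:=H_j+2(j+1)^2,\quad H_{j+1}:=2\sigma_j+\ell_{j+1}.
\]
Then $\frac49\le\ell_j\le2^j$. Dividing the last recursion by $2^{j+1}$ and summing,
\begin{equation}\label{eq:H}
\frac{H_j}{2^j}\le1+\sum_{i\ge0}\Big(\frac{2(i+1)^2}{2^i}+\frac1{(i+2)^2}\Big)<26 .
\end{equation}

Take the complete binary tree whose leaves have height $0$ and whose root has height $J$. A vector $z\in\R^M$ consists of a key $z_a\in\R$ for each node $a$ and a block $w_a\in\R^N$ for each leaf $a$. We write $e_a$ and $e_{a,l}$ for the coordinate vectors of $z_a$ and $w_{a,l}$. For a leaf $a$, define
\[
m_a:=\sqrt N\,\med_{1\le l\le N}\,(w_{a,l}+4\theta l)-\tfrac12,\qquad P_a:=\max\{-1,\ \min\{z_a,\ m_a,\ 1\}\}.
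\]
For a node $b$ of height $j$, let $\pi_b:=\lambda_j(\ell_j-z_b)_+$. For a node $a$ of height $j+1$, with left child $b$ and right child $b'$, define
\begin{equation}\label{eq:P}
P_a:=\max\big\{P_b,\ \ \sigma_j+P_{b'}-\pi_b,\ \ 2\sigma_j+\min\{z_a,\ell_{j+1}\}-\pi_b-\pi_{b'}\big\}.
\end{equation}
We call these three terms the first, second and third \emph{piece}. Finally, let
\[
Q:=P_{\rm root}-V,\qquad V(z):=\|(z+\theta\mathbf 1)_-\| .
\]

\begin{lemma}\label{lem:basic}
If $a$ has height $j$, then $-1\le P_a\le H_j$. The functions $P_a$, $-\pi_b$ and $-V$ are nondecreasing in every coordinate. The function $Q$ is Lipschitz with constant $L_Q:=242\sqrt N$.
\end{lemma}

\begin{proof}
The first two claims follow by induction on the height. The median is $1$-Lipschitz, so $P_a$ is $\sqrt N$-Lipschitz at a leaf. Passing from height $j$ to height $j+1$ adds at most $2\lambda_j$ to the Lipschitz constant. Since $V$ is $1$-Lipschitz, the constant of $Q$ is at most $\sqrt N+240J^3+1\le L_Q$.
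\end{proof}

The next lemma shows that $Q$ has no Goldstein stationary point while the key of the root is small. Let $\beta:=2\sqrt N+2^{J+1}$.

\begin{lemma}\label{lem:direction}
Let $\bar z\in\R^M$ satisfy $\bar z_{\rm root}<\theta$, and let $\mathcal B$ be the open ball of radius $r$ around $\bar z$. There is a vector $d$ such that
\[
\|d\|\le\tfrac32,\qquad d^T\bar z\le\beta,\qquad \nabla Q^Td\ge\tfrac35\ \text{ almost everywhere on }\mathcal B .
\]
\end{lemma}

\begin{proof}
All directions below are nonnegative. By Lemma~\ref{lem:basic}, no term of $Q$ decreases along them.

Suppose first that $V(\bar z)\ge4r$, and let $d=(\bar z+\theta\mathbf 1)_-/V(\bar z)$. Then $\|d\|=1$ and $d^T\bar z\le0$. For $z\in\mathcal B$,
\[
-\nabla V(z)^Td=\frac{(z+\theta\mathbf 1)_-^Td}{V(z)}\ge\frac{V(\bar z)-r}{V(\bar z)+r}\ge\frac35 ,
\]
as required.

Now suppose that $V(\bar z)<4r$, so that $V\le5r$ on $\mathcal B$. On $\mathcal B$, every key is then greater than $-1$. At least half of the coordinates of a block are no larger than the median in the definition of $m_a$. Hence this median is at least $-\theta-5r\sqrt{2/N}$, and $m_a>-1$ on $\mathcal B$. We prove the following claim by induction on the height $j$ of a node $a$.

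\smallskip\noindent
\emph{If $\bar z_a<\ell_j-r$, there is $d_a\ge0$ with $\nabla P_a^Td_a\ge1$ almost everywhere on $\mathcal B$ and}
\[
\|d_a\|\le\sqrt2+\textstyle\sum_{i<j}\lambda_i^{-1},\qquad d_a^T\bar z\le2\sqrt N+2^{j+1}.
\]

Let $a$ be a leaf. On $\mathcal B$ we have $z_a<1$, so $P_a=\min\{z_a,m_a\}$. Almost everywhere, its gradient is either $e_a$ or $\sqrt Ne_{a,l}$, where in the second case $l$ attains the median and $m_a<1$. In that case $w_{a,l}<3/2$, and so $\bar w_{a,l}\le2$. The claim holds with
\[
d_a=e_a+N^{-1/2}\textstyle\sum_{l:\,\bar w_{a,l}\le2}e_{a,l}.
\]

Let $a$ have height $j+1$ and children $b,b'$. There are three cases.
\begin{enumerate}
\item[(i)] Suppose that $\bar z_b<\ell_j-r$. Take $d_a=d_b+e_b/\lambda_j$. Along $d_a$, the first piece grows at rate at least $1$ by induction. So do the other two, because $-\pi_b=\lambda_j(z_b-\ell_j)$ on $\mathcal B$.
\item[(ii)] Suppose that $\bar z_b\ge\ell_j-r$ and $\bar z_{b'}<\ell_j-r$. On $\mathcal B$ we have $\pi_b\le2r\lambda_j<(j+1)^2$. The second piece then exceeds $\sigma_j-1-(j+1)^2\ge H_j$, so the first piece is never active. Take $d_a=d_{b'}+e_{b'}/\lambda_j$. The second piece grows at rate at least $1$ by induction, and the third does so through $-\pi_{b'}$.
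\item[(iii)] Suppose that $\bar z_b,\bar z_{b'}\ge\ell_j-r$. As in (ii), the first piece is never active. On $\mathcal B$ we have $-1<z_a<\ell_{j+1}$ and $\pi_{b'}<(j+1)^2$. Hence the third piece minus the second is $\sigma_j+z_a-P_{b'}-\pi_{b'}>0$. Only the third piece is active, and we take $d_a=e_a$.
\end{enumerate}
In cases (i) and (ii), the added vector has norm $1/\lambda_j$, and its inner product with $\bar z$ is at most $2^j$. In case (iii), $d_a^T\bar z\le2^{j+1}$. This proves the claim.

Since $\theta<\ell_J-r$, the claim applies to the root. As $\sqrt2+\sum_i\lambda_i^{-1}<3/2$, we may take $d=d_{\rm root}$.
\end{proof}

\subsection{Information Revealed by a Query}

List the nodes in post-order: the left subtree, then the right subtree, then the node itself. A \emph{state} consists of a current node $a$ and a set $S$ of revealed coordinates. The set $S$ consists of all coordinates of the nodes before $a$ and, if $a$ is a leaf, of some coordinates of $w_a$. The initial state consists of the first leaf and $S=\emptyset$. We call a state \emph{locked} if $a$ is a leaf and fewer than $(N+1)/2$ coordinates of $w_a$ are in $S$.

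\begin{lemma}\label{lem:local}
Let $(a,S)$ be a state, let $z^0\in\R^M$ vanish outside $S$, and let
\[
\mathcal N:=\{z:\|z-z^0\|_\infty<\theta\}.
\]
On $\mathcal N$, the function $Q$ depends only on the coordinates in $S$ and those of the node $a$. If the state is locked, it depends only on the coordinates in $S$ and one further coordinate of $w_a$, which is determined by the state and $z^0$.
\end{lemma}

\begin{proof}
On $\mathcal N$, every coordinate outside $S$ has absolute value less than $\theta$. Hence $V$ depends only on the coordinates in $S$. If a node $b$ of height $j$ does not precede $a$, then $z_b<\theta\le\ell_j/2$. By \eqref{eq:H},
\begin{equation}\label{eq:closed}
\pi_b\ge60\cdot2^j>H_{j+1}+1\quad\text{on }\mathcal N .
\end{equation}

Consider a proper ancestor of $a$, with children $b,b'$ of height $j$. If $a$ lies in the subtree of $b$, then \eqref{eq:closed} holds for $b$. The second and third pieces in \eqref{eq:P} are then below $-1$, and the maximum equals $P_b$. If $a$ lies in the subtree of $b'$, then \eqref{eq:closed} holds for $b'$. The third piece is then below the second. In this case the maximum is a function of $P_{b'}$ and of coordinates in the subtree of $b$, all of which are in $S$. Descending from the root, we find that $P_{\rm root}$ is a function of $P_a$ and the coordinates in $S$. All proper descendants of $a$ precede it, so the first claim follows.

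Now let the state be locked. At least $(N+1)/2$ of the numbers $w_{a,l}+4\theta l$ are at most $5N\theta$ on $\mathcal N$. Thus $m_a\le0.05-0.5<z_a$, and $P_a$ is a function of $m_a$ alone. Let $m^0$ be the median of these numbers at $z^0$. On $\mathcal N$, the median differs from $m^0$ by less than $\theta$. Suppose that $w_{a,l}$ is unrevealed and $|4\theta l-m^0|\ge2\theta$. Then $w_{a,l}+4\theta l$ never equals the median on the cube $\mathcal N$, so the median does not depend on $w_{a,l}$ there. At most one index $l$ satisfies $|4\theta l-m^0|<2\theta$, which proves the second claim.
\end{proof}

We now hide the coordinates in a space of high dimension $n$. Let $U\in\R^{n\times M}$ have orthonormal columns. Let $R:=20L_Q(\beta+1)$, let $\Pi$ be the projection onto $\{\|x\|\le2R\}$, and define
\begin{equation}\label{eq:F}
F_U(x):=-Q(U^T\Pi(x))+2L_Q(\|x\|-R)_+ .
\end{equation}
By Lemma~\ref{lem:basic} and \eqref{eq:H}, $F_U$ is $726\sqrt N$-Lipschitz and $F_U(0)-\inf F_U\le27\cdot2^J$.

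\begin{lemma}\label{lem:nonstationary}
If the root key of $U^T\Pi(x)$ is less than $\theta$, then $\dist(0,\partial_{r/2}F_U(x))\ge1/3$.
\end{lemma}

\begin{proof}
It suffices to find a vector $u$ with $\|u\|\le3/2$ and $\nabla F_U^Tu\le-1/2$ almost everywhere on the open ball of radius $r$ around $x$.

If $\|x\|\ge R+r$, take $u=-x/\|x\|$. On the ball, the derivative along $u$ of the second term in \eqref{eq:F} is at most $-\frac32L_Q$. That of the first term is at most $L_Q$.

If $\|x\|<R+r$, then $\Pi$ is the identity on the ball. Take $u=Ud$, where $d$ is given by Lemma~\ref{lem:direction} for $\bar z=U^Tx$. The derivative of the first term is at most $-3/5$ almost everywhere. At a point $x'$ of the ball with $\|x'\|>R$, the derivative of the second term is
\[
2L_Q\,d^TU^Tx'/\|x'\|\le2L_Q(\beta+1)/R=1/10 ,
\]
and it vanishes when $\|x'\|<R$.
\end{proof}

\begin{lemma}\label{lem:queries}
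Let $k:=2^J(N+1)/2$ and $n\ge M+16R^2M(k+1)/\theta^2$, and let $U$ be uniformly distributed. If an algorithm makes at most $k$ queries to an exact local oracle for $F_U$, then its output $x$ satisfies $\dist(0,\partial_{r/2}F_U(x))\ge1/3$ with probability at least $3/4$.
\end{lemma}

\begin{proof}
Fix the random seed of the algorithm, and assume that it makes exactly $k$ queries. We run it against an auxiliary oracle that maintains a state $(a,S)$. Given a query $x$, this oracle forms $z^0$ by setting the coordinates of $U^T\Pi(x)$ outside $S$ to zero. It then updates the state as follows.
\begin{itemize}
\item If the state is locked, it adds to $S$ the one coordinate given by Lemma~\ref{lem:local}. If none is needed, it adds the first unrevealed coordinate of $w_a$.
\item Otherwise, it adds all coordinates of $a$ to $S$ and moves to the next node.
\end{itemize}
It answers the query using the function obtained from \eqref{eq:F} by replacing the columns of $U$ outside the new set $S$ by zero. Each of the $2^J$ leaves takes more than $(N+1)/2$ queries to complete. Therefore the key of the root is still unrevealed after $k$ queries.

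In this auxiliary run, each query, each update and the output are functions of the columns revealed earlier. Hence, given the history, each unrevealed column $u_i$ is uniformly distributed on the unit sphere of the orthogonal complement of the revealed columns. For the next query or the output $x$, this gives
\[
\E[(u_i^T\Pi(x))^2]\le4R^2/(n-M).
\]
Apply Markov's inequality and a union bound over the $M$ columns and the $k+1$ points. With probability at least $3/4$, every one of these points satisfies $|u_i^T\Pi(x)|<\theta$ for all columns that are unrevealed when the point is chosen.

On this event, $U^T\Pi(x)$ lies in the open cube $\mathcal N$ of Lemma~\ref{lem:local} at each query. The function used by the auxiliary oracle therefore agrees with $F_U$ in a neighborhood of the query. By induction, the auxiliary run and the true run coincide. At the output, the key of the root is less than $\theta$, and Lemma~\ref{lem:nonstationary} applies.
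\end{proof}

\subsection{Complexity Results}

Rescaling gives the second main result.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ with the following property. Let $G,\Delta,\delta,\epsilon>0$ satisfy
\begin{equation}\label{eq:range}
\frac{\Delta}{\delta\epsilon}\ge C\qquad\text{and}\qquad\frac G\epsilon\ge C\log^3\Big(\frac\Delta{\delta\epsilon}\Big).
\end{equation}
Then there is a random $G$-Lipschitz function $h:\R^n\to\R$, with $h(0)=0$, $\inf h\ge-\Delta$ and $n$ polynomial in $G/\epsilon$ and $\Delta/(\delta\epsilon)$, such that the following holds. If a randomized algorithm makes at most
\[
\frac{\Delta G^2}{C\delta\epsilon^3}
\]
queries to an exact local oracle for $h$, then its output $x$ satisfies $\dist(0,\partial_\delta h(x))\ge4\epsilon$ with probability at least $3/4$.
\end{theorem}

\begin{proof}
Let $N$ be the largest odd integer that is at most $(G/(9000\epsilon))^2$, and let
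\[
J=\lfloor\log_2(\Delta/(10^6\delta\epsilon))\rfloor .
\]
If $C$ is large enough, \eqref{eq:range} ensures that $N\ge1$, $J\ge0$ and $N\ge J^6$. With $s:=2\delta/r=2000\delta$, define
\[
h(x):=12s\epsilon\,\big(F_U(x/s)-F_U(0)\big).
\]
Its Lipschitz constant is at most $12\cdot726\sqrt N\epsilon\le G$. It is bounded below by $-12s\epsilon\cdot27\cdot2^J\ge-\Delta$. Moreover,
\[
\partial_\delta h(x)=12\epsilon\,\partial_{r/2}F_U(x/s).
\]
The result follows from Lemma~\ref{lem:queries}, since $2^J(N+1)/2\ge\Delta G^2/(C\delta\epsilon^3)$ for $C$ large enough.
\end{proof}

\begin{corollary}\label{cor:lower}
Let \eqref{eq:range} hold. Consider a randomized algorithm that attains $\E[\chi_\delta(x,y)]\le\epsilon$ on all problems that satisfy Assumptions~\ref{as:lip} and~\ref{as:licq} with given constants, in every dimension. Suppose that all oracles are exact and that $x_0$ is feasible. Then, whatever the value of $\epsilon_c$, the following bounds hold in the worst case.
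\begin{enumerate}
\item[(a)] For any $m\ge1$ and $\kappa=\sqrt m$, the expected number of objective evaluations is $\Omega(\Delta G^2/(\delta\epsilon^3))$, even if the constraints are linear and known.
\item[(b)] For $m=1$ and any $\kappa\ge2$, the expected number of constraint evaluations is $\Omega(\kappa^2\Delta G^2/(\delta\epsilon^3))$, even if the objective is linear and known.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $x=(u,v)$ with $v\in\R^m$, and let $x_0=0$.

For (a), take $f(u,v)=h(u)$ and $c(u,v)=v$, with $h$ from Theorem~\ref{thm:lower}. The assumptions hold with $G_c=1$ and $\mu=m^{-1/2}$, and $\chi_\delta(x,y)\ge\dist(0,\partial_\delta h(u))$.

For (b), take $h$ from Theorem~\ref{thm:lower} with $\kappa G/2$ in place of $G$, and let
\[
f(u,v)=Gv,\qquad c(u,v)=v-h(u)/G .
\]
The assumptions hold with $G_c=\kappa$, $\mu=1$ and $\flow=-\Delta$. Every element of $\partial_\delta f(x)+y\,\partial_\delta c(x)$ has the form $(-yg/G,\ G+y)$ with $g\in\partial_\delta h(u)$. Either $|G+y|\ge G/2$ or $|y|\ge G/2$, so
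\[
\chi_\delta(x,y)\ge\tfrac12\min\{G,\ \dist(0,\partial_\delta h(u))\}.
\]

Thus, in both cases, $\dist(0,\partial_\delta h(u))\ge4\epsilon$ implies $\chi_\delta(x,y)\ge2\epsilon$. Each counted evaluation can be simulated by one query to $h$. Suppose that their expected number is at most one tenth of the budget in Theorem~\ref{thm:lower}. By Markov's inequality, the budget is exceeded with probability at most $1/10$. Hence $\E[\chi_\delta]\ge2\epsilon(\frac34-\frac1{10})>\epsilon$, which is a contradiction.
\end{proof}

Suppose that $\kappa$ is bounded, that $\Delta\ge G\delta$ and that \eqref{eq:range} holds. Theorem~\ref{thm:upper} and Corollary~\ref{cor:lower} then show that the complexity of \eqref{eq:problem} is $\Theta(\Delta G^2/(\delta\epsilon^3))$, apart from the additive logarithmic cost of the tolerance $\epsilon_c$. For fixed $G$ and $\Delta$, condition \eqref{eq:range} covers every regime in which $\delta\le1$ is a power of $\epsilon$ and $\epsilon$ is small. For $m=0$, Theorem~\ref{thm:lower} matches the upper bound of \cite{CMO}. Thus exact values and subgradients do not improve the dimension-free rate of nonsmooth nonconvex optimization.

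\section{Conclusion}\label{sec:conclusion}

We have shown that Lipschitz equality constraints can be handled at the optimal rate of unconstrained nonsmooth optimization, and that feasibility to high accuracy costs only a logarithmic number of constraint evaluations. We have also shown that this rate comes from nonsmoothness alone. It remains optimal when there is no noise, and it applies to the constraints as well as to the objective.

Several questions remain. The upper bound grows as $\kappa^3$, while our lower bounds grow as $\kappa^2$ for the constraints and do not grow with $\kappa$ for the objective. We prove nothing about the optimality of the rate when $\delta$ is so small that \eqref{eq:range} fails. Finally, \eqref{eq:goal} uses the multiplier rule with a sum of subdifferentials. The lower bounds carry over to the sharper condition $\dist(0,\partial_\delta(f+y^Tc)(x))\le\epsilon$, but we do not know whether that condition can be reached at the same rate.

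\end{document}
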